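\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\tr{\operatorname{tr}}
\newcommand\He{\operatorname{He}}
\newcommand\eps{\varepsilon}
\newcommand\Bw{\mathbf{w}}
\newcommand\CD{\mathcal D}
\newcommand\CE{\mathcal E}
\newcommand\CG{\mathcal G}
\newcommand\CL{\mathcal L}
\newcommand\CM{\mathcal M}
\newcommand\CN{\mathcal N}
\newcommand\CQ{\mathcal Q}
\newcommand\CR{\mathcal R}
\newcommand\CV{\mathcal V}
\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

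\begin{document}

\title{Haar domination of eigenvectors in Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52}

\begin{abstract}
We show that every event which is rare for a uniformly random orthonormal $k$-frame is almost as rare for the eigenvectors of a subgaussian Wigner matrix. The event is arbitrary, the entries may be discrete, and the comparison holds down to exponentially small distances and probabilities. The same is true for normal vectors. Concentration inequalities for eigenvectors follow as special cases.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $A=(a_{ij})$ is a symmetric $N\times N$ matrix whose entries with $i\le j$ are independent copies of a centered random variable $\xi$ of unit variance. We assume only that for some $K_0>0$ and all $t\ge0$,
\[
\P(|\xi|\ge t)\le 2\exp(-t^2/K_0).
\]
Random signs are the main example.

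Fix $k\ge1$. A \emph{frame} is an $N\times k$ matrix with orthonormal columns. Let $\CV$ be the set of frames, with the Hilbert--Schmidt distance and the rotation invariant probability measure $\sigma$. For $k=1$ this is the unit sphere. An \emph{eigenframe} is a frame whose columns are eigenvectors of $A$. In the Gaussian orthogonal ensemble, rotation invariance and a union bound give the following.

\begin{fact}\label{fact:GOE}
For every closed set $S\subset\CV$, a GOE matrix has an eigenframe in $S$ with probability at most $(2N)^k\sigma(S)$.
\end{fact}

Thus each estimate for the uniform measure is an estimate for all GOE eigenvectors at once. For other ensembles such properties have been established one at a time; see the survey \cite{OVW}. Delocalization in the sup-norm goes back to \cite{ESY}. The optimal order $\sqrt{\log N/N}$ was reached in \cite{BL}, and the precise tail at probability $N^{-D}$ in \cite{Os}. Quadratic forms in eigenvectors are controlled up to a factor $N^{o(1)}$ in \cite{CES}. Lower bounds for the mass of a set of coordinates come from the geometric method of \cite{RV-gap}. Limit laws for coordinates and for order statistics appear in \cite{KY,BY,BL2,BBS}. The parallel question for the normal vector of $N-1$ rows was studied in \cite{NV} for iid matrices. Nguyen \cite{Ng} treated the symmetric case by means of a concentration theorem for the distance from a row to the span of other rows.

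We prove that Fact \ref{fact:GOE} itself is universal.

\begin{theorem}[Main result, Haar domination]\label{thm:main}
For every $k\ge1$ and $0<\delta<1$ there are constants $C,c>0$, depending only on $\xi,k,\delta$, such that for every closed set $S\subset\CV$,
\[
\P(A\text{ has an eigenframe in }S)\le N^C\sigma(S^+)^{1-\delta}+Ce^{-cN}.
\]
Here $S^+$ is the set of frames within distance $e^{-cN}$ of $S$.
\end{theorem}

\begin{theorem}[Normal vectors]\label{thm:normal}
Let $k=1$ and let $\Bw$ be a fixed unit vector. The same bound holds for the probability that some $x\in S$ satisfies $Ax\in\R\Bw$.
\end{theorem}

For $\Bw=e_1$ the vector $x$ is normal to the rows $2,\dots,N$ of $A$.

No symmetry or regularity of $S$ is required, and there is no restriction on the position of the eigenvalues. The form of the bound is essentially forced. By averaging, some rotation of $S$ contains an eigenframe with probability at least $\sigma(S)$, so the exponent cannot exceed one. For signs, $e_1-e_2$ is an eigenvector with probability $2^{1-N}$, so the last term is needed. There are fewer than $2^{N^2+1}$ sign matrices, so the radius $e^{-cN}$ cannot be replaced by $e^{-CN}$ with $C$ large. On the other hand, the factor $N^C$ makes the theorem silent about sets of moderate measure, and it does not contain the limit laws cited above.

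The proof uses neither local laws nor Dyson Brownian motion. We estimate, in two ways, the expected volume of the frames $V$ for which $AV-V\Lambda$ is exponentially small for some diagonal $\Lambda$. This is a substitute for the Kac--Rice formula, versions of which have been used for matrices with a Gaussian component (see for instance \cite{FSS,Os}). There are three obstacles:
\begin{enumerate}
\item the probability that $AV$ is exponentially close to $V\Lambda$ must be bounded without the factor $C^N$ that net arguments lose;
\item frames with additive structure, for which such a bound is false, must be excluded;
\item the Jacobian, a product of characteristic polynomials, must be bounded up to a power of $N$.
\end{enumerate}

For (1) we use an exponential tilt and Fourier analysis. Our treatment of high frequencies follows the architecture of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1,CJMS2}: one passes to a thin block, conditions its rows on a small ball event, and decomposes according to the rank. Claim \ref{claim:rank} is a weak form of their negative correlation theorem. For (2) we stop at the first scale at which structure appears, as in \cite{RV,Tik}, and apply (1) at that scale. For (3) we prove the following bound by a martingale argument. The second moment of the characteristic polynomial at fixed points was computed in \cite{Kos}.

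\begin{theorem}\label{thm:det}
For every $p\ge2$ there is a constant $C$ such that $\E\CD^p\le N^C$ for $N\ge2$, where
\[
\CD:=\sup_{|x|\le3\sqrt N}\frac{|\det(A-x-iN^{-1/2})|}{\sqrt{N!}\;e^{x^2/4}}.
\]
\end{theorem}

We now list some applications. The first is L\'evy's concentration inequality for eigenvectors, with the Gaussian constant in the exponent.

\begin{corollary}\label{cor:Levy}
Let $f$ be a $1$-Lipschitz function on the unit sphere with median $M_f$, and let $0<\delta<1$. For all $t>0$,
\[
\P\Big(|f(u)-M_f|\ge\frac{t}{\sqrt N}\text{ for some unit eigenvector }u\Big)\le N^Ce^{-(1-\delta)t^2/2}+Ce^{-cN}.
\]
The same bound holds for the unit vectors $x$ of Theorem \ref{thm:normal}.
\end{corollary}

One may take for $f$ the distance to any fixed subspace or set. The choice $f=\|\cdot\|_\infty$ shows that normal vectors satisfy $\|x\|_\infty=O(\sqrt{\log N/N})$ with probability $1-N^{-D}$ for any fixed $D$. The bound in \cite{Ng} was $O(\log^{3/2}N/\sqrt N)$.

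Next is eigenstate thermalization with Hanson--Wright tails. For bounded $M$ it replaces the factor $N^{o(1)}$ of \cite{CES} by $O(\sqrt{\log N})$.

\begin{corollary}\label{cor:ETH}
Let $M$ be a fixed symmetric matrix of trace zero and let $t\ge1$. With probability at least $1-N^Ce^{-t}-Ce^{-cN}$, any two unit eigenvectors $u,u'$ which are equal or orthogonal satisfy
\[
|\langle u,Mu'\rangle|\le \frac CN\big(\sqrt t\,\|M\|_{HS}+t\|M\|\big).
\]
\end{corollary}

Finally, we obtain asymptotics for the smallest mass of a set of coordinates, and an exact statement which uses the exponential resolution. For comparison, \cite{RV-gap} gives the lower bound $c(m/N)^6$ for $m\ge CN^{6/7}$; see \cite{LO,LT} for non-Hermitian matrices.

\begin{corollary}\label{cor:gap}
\begin{enumerate}[(i)]
\item For each $\eta>0$ there are $C,c>0$ such that for $C\log N\le m\le cN$, with probability at least $1-Ce^{-cm}$, every unit eigenvector $u$ satisfies
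\[
\Big|\,(N/m)^{3/2}\min_{|I|=m}\|u_I\|_2-\sqrt{\pi/6}\,\Big|\le\eta.
\]
\item For fixed $k$, with probability at least $1-Ce^{-cN}$, no $k\times k$ minor of an eigenframe vanishes.
\end{enumerate}
\end{corollary}

As for notation, $|\cdot|$ denotes the Euclidean norm, the Hilbert--Schmidt norm or the cardinality, and $\|\cdot\|$ is the operator norm. The rows of $V\in\R^{N\times k}$ are vectors $V_i\in\R^k$, and $V_I$ is the submatrix with rows in $I$. We always assume that $N$ is large. The constants $C,c$, and those implicit in $O(\cdot)$, may change from line to line and may depend on all fixed parameters.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:normal}: main ingredients}\label{sec:main}

We treat the two theorems together. For $\lambda\in\CQ:=[-3\sqrt N,3\sqrt N]^k$ put
\[
Z_\lambda(V):=AV-V\Lambda-Y,
\]
where $(\Lambda,Y)=(\operatorname{diag}(\lambda),0)$ for Theorem \ref{thm:main}, and $k=1$, $(\Lambda,Y)=(0,\lambda\Bw)$ for Theorem \ref{thm:normal}. Call $(V,\lambda)\in\CV\times\CQ$ a \emph{solution} if $Z_\lambda(V)=0$. Let $\fm$ be the product of $\sigma$ and the uniform probability measure on $\CQ$.

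\begin{theorem}\label{thm:joint}
For every closed $S\subset\CV\times\CQ$, the probability that $S$ contains a solution is at most $N^C\fm(S^+)^{1-\delta}+Ce^{-cN}$, where $S^+$ is the $e^{-cN}$-neighborhood of $S$.
\end{theorem}

Both theorems follow by taking $S$ to be a product with $\CQ$, because of the norm bound in the next lemma. The choice $S=\CV\times\{0\}$ recovers the exponential bound of \cite{CJMS1,CJMS2} for the singularity probability, which we do not use.

\begin{lemma}\label{lem:flat}
For every $\delta'>0$ there is $\kappa\in(0,1)$ such that, with probability $1-O(e^{-cN})$, we have $\|A\|\le\frac52\sqrt N$ and every solution $(U,\lambda)$ satisfies $|U_I|\le\delta'$ for all $|I|\le\kappa N$.
\end{lemma}

This is a macroscopic form of the argument of \cite{ESY}. It is proved in Appendix \ref{app}.

\subsection*{Parameters}
Let $q=2/\delta$, and let $\delta_1>0$ be sufficiently small in terms of $\xi,k,q$. Let $\xi'$ be an independent copy of $\xi$ and put $\bar\xi=\xi-\xi'$. Let $\chi$ be the indicator of $\{|\xi|,|\xi'|\le K\}$, with $K$ so large that $\E\chi\bar\xi^2\ge2(1-\delta_1)$. Define
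\[
\psi(t)=\E\chi(1-\cos t\bar\xi),\qquad \Psi(x)=\sum_i\psi(x_i).
\]
This is a variant of the $\xi$-norm of \cite{TV}. Since $1-\cos2x=2\sin^2x$, Minkowski's inequality shows that $\sqrt\Psi$ is subadditive. Moreover $\psi(t)\le\min(2,t^2)$, and there is $t_0\in(0,1]$ with $\psi(t)\ge t^2/2$ for $|t|\le t_0$.

Let $\Gamma(s)=\log\E e^{s\xi}$ and $\phi_s(t)=\E e^{(s+it)\xi-\Gamma(s)}$. We have
\[
1-|\phi_s(t)|^2=\E(1-\cos t\bar\xi)e^{s(\xi+\xi')-2\Gamma(s)}.
\]
Hence there is $s_0\in(0,\delta_1]$ such that
\begin{equation}\label{eq:phi}
|\phi_s(t)|\le e^{-(1-\delta_1)\psi(t)/2}\le e^{-\psi(t)/3}\qquad(|s|\le s_0,\ t\in\R).
\end{equation}
Take $\kappa$ from Lemma \ref{lem:flat} with $\delta'=\delta_1/3$, and set
\[
\tau=t_0\sqrt{\kappa/2k},\qquad\gamma=\frac{s_0}{9\sqrt k},\qquad B=N^{1/100},\qquad k'=\binom k2.
\]
Next, $\alpha>0$ is sufficiently small in terms of all preceding constants. Last, $c_*\in(0,1]$ is sufficiently small in terms of these and of $\alpha$. We write $C_0$ for constants independent of $\alpha$, and $C_1$ for constants depending only on $\xi$ and $k$.

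\begin{definition}
A frame $V$ is \emph{$u$-flat} if $|V_I|\le u\delta_1$ for all $|I|\le\kappa N$, and $|V_I|\le u\gamma\sqrt\alpha$ for all $|I|\le N/B$. Let $\CG(\eps)$ be the set of $1$-flat frames such that
\[
\Psi(Vt)+\eps^2|t|^2\ge\alpha N\qquad\text{for all }t\in\R^k,\ |t|\ge\tau\sqrt N.
\]
\end{definition}

By two applications of Lemma \ref{lem:flat}, all solutions are $\frac13$-flat with probability $1-O(e^{-cN})$. The next two results resolve obstacles (1) and (2).

\begin{theorem}[Local bound, key estimate]\label{thm:local}
Let $e^{-c_*N}\le\eps\le1$. There are functions $p_0,p_1\ge0$ on $\CV$ with $\int p_0^q\,d\sigma\le C$ and $\int p_1\,d\sigma\le N^{-cN}$ such that, for all $V\in\CG(\eps)$ and $\lambda\in\CQ$,
\[
\E e^{-|Z_\lambda(V)|^2/2\eps^2}\le\eps^{Nk-k'}e^{(\eps^2/8-1/4)|\Lambda|^2}\big(p_0(V)+p_1(V)\big).
\]
\end{theorem}

\begin{theorem}[Structure theorem]\label{thm:structure}
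Let $e^{-c_*N}\le\eps\le1$. With probability $1-O(e^{-cN})$, the set $\CG(\eps)$ contains every $\frac12$-flat frame $U$ that satisfies $|Z_\lambda(U)|\le2\sqrt{kN}\eps$ for some $\lambda\in\CQ$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
Put $\eps=e^{-c_*N}$. We work on the event that $\|A\|\le\frac52\sqrt N$, all solutions are $\frac13$-flat, and the conclusion of Theorem \ref{thm:structure} holds. Let $(U,\lambda^0)\in S$ be a solution and let $|\lambda-\lambda^0|\le\eps/N$.

The tangent space $T$ of $\CV$ at $U$ consists of the $X$ for which $U^TX$ is antisymmetric. Its dimension is $d=Nk-k'-k$. Put $\CM X=AX-X\Lambda$ and
\[
T_0=\{X\in T:\ |\CM X|^2+|X|^2/N\le2Nk\eps^2\}.
\]
On $T_0$ we have $|X|=O(N\eps)$. The chart
\[
V(X)=(U+X)(I+X^TX)^{-1/2}=U+X+O(|X|^2)
\]
is therefore injective on $T_0$, with Jacobian $1+o(1)$. For $V=V(X)$ we have $|Z_\lambda(V)|\le|\CM X|+2\eps/N$, and so
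\[
|Z_\lambda(V)|^2\le|\CM X|^2+\eps^2\le4Nk\eps^2.
\]
Also $V$ is $\frac12$-flat. Hence $V\in\CG(\eps)$, and $(V,\lambda)\in S^+$ provided $c\le c_*/2$.

By Markov's inequality, $T_0$ carries at least half of the Gaussian integral of $\exp(-(|\CM X|^2+|X|^2/N)/2\eps^2)$ over $T$. Thus
\[
\int_{T_0}e^{-|\CM X|^2/2\eps^2}dX\ge\tfrac12(2\pi\eps^2)^{d/2}\det{}_T(\CM^*\CM+1/N)^{-1/2},
\]
where $\det_T$ is the determinant of the compression to $T$. All eigenvalues of $\CM^*\CM+1/N$ are at least $1/N$, and $T$ has bounded codimension. By interlacing, this determinant is at most
\[
N^C\prod_{l=1}^k|\det(A-\Lambda_{ll}-iN^{-1/2})|^2\le N^C(\CD^2N!)^ke^{|\Lambda|^2/2}.
\]
The Riemannian volume of $\CV$ is at most $N^C\operatorname{vol}(S^{N-1})^k$. By Stirling's formula, $\operatorname{vol}(S^{N-1})\sqrt{N!}\le N^C(2\pi)^{N/2}$. Combining these estimates and integrating over $\lambda$, we get
\begin{equation}\label{eq:KR}
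\int_{S^+\cap(\CG(\eps)\times\CQ)}e^{|\Lambda|^2/4}e^{-|Z_\lambda(V)|^2/2\eps^2}\,d\fm\ \ge\ N^{-C}\CD^{-k}\eps^{Nk-k'}.
\end{equation}

Let $x=\fm(S^+)+e^{-N}$. By Theorem \ref{thm:local} and H\"older's inequality, the left side of \eqref{eq:KR} has expectation at most $C\eps^{Nk-k'}x^{1-\delta/2}$. So the probability that \eqref{eq:KR} holds and $\CD^k\le x^{-\delta/2}$ is at most $N^Cx^{1-\delta}$. By Theorem \ref{thm:det} with $p=2k/\delta$, we have $\P(\CD^k>x^{-\delta/2})\le N^Cx$. The theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:local}: preparation}

We begin with two standard tools. The first is a form of the Herbst argument; compare \cite{BG}.

\begin{lemma}\label{lem:gauss}
If $f\ge0$ and $\sqrt f$ is an $L$-Lipschitz function of a standard Gaussian vector, then $\E e^{-f}\le\exp(-\E f/(1+2L^2))$.
\end{lemma}

\begin{proof}
Let $H(x)=\log\E e^{-xf}$. Since $|\nabla f|^2\le4L^2f$, the logarithmic Sobolev inequality gives $xH'-H\le-2L^2x^2H'$. Hence $(1+2L^2x)H(x)/x$ is nonincreasing. Its limit at $0$ is $-\E f$.
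\end{proof}

We use it together with the following identity, valid for a centered Gaussian variable $g$ of variance $v$:
\begin{equation}\label{eq:shift}
\E\psi(x+g)=\E\chi(1-e^{-v\bar\xi^2/2})+\E\chi(1-\cos x\bar\xi)e^{-v\bar\xi^2/2}.
\end{equation}
The right side is at least $cv$ for $v\le1$. For sufficiently small $v$ it is at least $(1-2\delta_1)v+\psi(x)/2$.

\begin{fact}\label{fact:corner}
If $l+k<N$, any $l$ rows of a uniform frame have density proportional to $\det(I-X^TX)^{(N-l-k-1)/2}$ on $\{\|X\|<1\}$. For $l=\lfloor N/2\rfloor$, this density is at most $C_1^N$ times that of a matrix of independent centered Gaussians of variance $1/N$.
\end{fact}

The formula is in \cite[Chapter 7]{Ea}. For the second statement, bound the normalizing constant by integrating over $|X|\le1/2$, and note that $|X|^2\le k$ on the support.

Now fix $V\in\CG(\eps)$ and $\lambda\in\CQ$. If $|J|\ge(1-\alpha/4)N$, then
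\begin{equation}\label{eq:robust}
\Psi(V_Jt)+\eps^2|t|^2\ge c\min(|t|^2,N)\qquad(t\in\R^k).
\end{equation}
For $|t|\ge\tau\sqrt N$ this follows from $\psi\le2$. For $|t|\le\tau\sqrt N$, all but $\kappa N/2$ rows satisfy $|\langle V_j,t\rangle|\le t_0$, so flatness gives $\Psi(V_Jt)\ge(1-\delta_1^2)|t|^2/2$. Since $c_*$ is small, \eqref{eq:robust} implies that for $R\ge0$,
\begin{equation}\label{eq:tail}
\int_{|t|\ge R}e^{-(\Psi(V_Jt)+\eps^2|t|^2)/100}\,dt\le Ce^{-c\min(R^2,N)}.
\end{equation}

Put $s_{ij}=\langle V_i,\Lambda V_j\rangle$, so that $\sum_{i,j}s_{ij}^2=|\Lambda|^2$. Let
\[
\CR=\{j:|V_j|^2\le8k/\alpha N\}.
\]
Then $|\CR^c|\le\alpha N/8$. All rows of $V$ have norm at most $\gamma\sqrt\alpha$, so our choice of $\gamma$ gives
\begin{equation}\label{eq:regular}
|s_{ij}|\le s_0\quad\text{whenever }j\in\CR.
\end{equation}

Let $h=V\Lambda/2$ and $Z=Z_\lambda(V)$. We have
\[
e^{-|Z|^2/2\eps^2}=e^{\eps^2|h|^2/2}\,e^{\langle h,Z\rangle}\,e^{-|Z+\eps^2h|^2/2\eps^2},
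\]
\[
\langle h,Z\rangle=\sum_{i<j}a_{ij}s_{ij}+\frac12\sum_ia_{ii}s_{ii}-\frac{|\Lambda|^2}2.
\]
For $\Theta\in\R^{N\times k}$ with rows $\theta_i$, define
\[
t_{ij}=\langle\theta_i,V_j\rangle+\langle\theta_j,V_i\rangle,\qquad F(\Theta)=\prod_{i<j}|\phi_{s_{ij}}(t_{ij})|.
\]
Writing $e^{-|Z+\eps^2h|^2/2\eps^2}$ as a Fourier integral, we obtain
\begin{equation}\label{eq:fourier}
\E e^{-|Z|^2/2\eps^2}\le\eps^{Nk}e^{(\eps^2/8-1/4)|\Lambda|^2}\,\frac{e^{\Delta}}{(2\pi)^{Nk/2}}\int F(\Theta)e^{-\eps^2|\Theta|^2/2}d\Theta,
\end{equation}
where
\[
\Delta=\sum_{i<j}\Gamma(s_{ij})+\sum_i\Gamma(s_{ii}/2)-|\Lambda|^2/4.
\]
Since $\Gamma(s)\le C_1s^2$, we always have $\Delta\le CN$.

Let $\fa$ be the space of antisymmetric $k\times k$ matrices. It has dimension $k'$, and for $k=1$ integration over $\fa$ means evaluation at $0$. The function $F$ is invariant under $\Theta\mapsto\Theta+V\beta$ for $\beta\in\fa$. Put
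\[
\CL=\Big\{\Theta:\sum_j\min(|\theta_j|^2,N)\le NB\Big\}.
\]
The \emph{low frequencies} $\Theta\in\CL+V\fa$ will produce $p_0$. The remaining \emph{high frequencies} will produce $p_1$.

\section{Proof of Theorem \ref{thm:local}: treatment for low frequencies}

Let $H=\{i:|V_i|>B/\sqrt N\}$ and $\mu=|V_H|^2$. Then $|H|\le N\mu/B^2\le N/B$, and so $\mu\le\gamma^2\alpha$ by flatness. Define
\[
M_1=\sum_{j\notin H}V_j,\qquad M_3=\sum_{j\notin H}V_j^{\otimes3},\qquad m_4=\sum_{j\notin H}|V_j|^4\le kB^2/N,
\]
\[
\Xi=1+(Nm_4)^2+N^{3/2}|M_3|^2+N^{-1/2}|M_1|^2.
\]
We will show that the low frequencies in \eqref{eq:fourier} contribute at most the amount allowed by
\[
p_0(V)=\exp(C\Xi+C_1\delta_1N\mu).
\]

\begin{lemma}
If $\delta_1$ is small enough in terms of $\xi,k,q$, then $\int p_0^q\,d\sigma\le C$.
\end{lemma}

\begin{proof}
The measure $\sigma$ is invariant under sign changes of the rows. Given the rows up to sign, the coordinates of $M_1$ and $M_3$ are Rademacher sums, of variance at most $1$ and $kB^4/N^2$ respectively. So the last two terms of $\Xi$ have bounded exponential moments of every fixed order.

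The $\ell^4$ norm of a column is $1$-Lipschitz with median $O(N^{-1/4})$. By concentration of measure on $\CV$ (see \cite{MS}), $Nm_4\le C$ outside a set of measure $O(e^{-c\sqrt N})$. Since $(Nm_4)^2\le k^2B^4$ everywhere, this term also has bounded exponential moments of every fixed order.

Finally, $\sqrt\mu$ is at most twice the distance from $V$ to the set of matrices whose rows have norm at most $B/(2\sqrt N)$. That distance is $1$-Lipschitz with median zero. Hence $\int e^{N\mu/C_1}d\sigma\le C$, and H\"older's inequality finishes the proof.
\end{proof}

{\bf Step 1: The tilt.} We claim that
\begin{equation}\label{eq:Delta}
\Delta\le C\Xi+C_1\delta_1N\mu.
\end{equation}
The terms $s_{ij}^2/2$ with $i<j$ sum to at most $|\Lambda|^2/4$. For $i,j\notin H$ we have $s_{ij}=o(1)$, and we use $\Gamma(s)=s^2/2+\kappa_3s^3/6+O(s^4)$, where $\kappa_3=\E\xi^3$. Here
\[
\Big|\sum_{i,j\notin H}s_{ij}^3\Big|\le27N^{3/2}|M_3|^2,\qquad\sum_{i,j\notin H}s_{ij}^4\le81N^2m_4^2,\qquad\sum_{i\notin H}s_{ii}^2\le9Nm_4.
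\]
For $i\in H$ we use $\Gamma(s)\le s^2/2+C_1\min(|s|^3,s^2)$. By \eqref{eq:regular} and flatness,
\[
\sum_{j\in\CR}|s_{ij}|^3+\sum_{j\notin\CR}s_{ij}^2\le9N|V_i|^2(s_0+\delta_1^2).
\]
The second sum includes $j=i$. This proves \eqref{eq:Delta}.

{\bf Step 2: Removing the invariant directions.} For $L\subset H^c$ with $|L|\le N/B^3$, write $J=(H\cup L)^c$ and $G=V_J^TV_J$. Then
\[
\tr(I-G)=\mu+|V_L|^2,\qquad |V_L|^2\le|L|B^2/N\le1/B.
\]
Let $\pi\Theta$ be the antisymmetric part of $V_J^T\Theta_J$. Let $\Omega_L$ be the set of $\Theta$ such that
\[
|\theta_j|\le3B^2\ (j\in J),\qquad|\theta_i|\ge B^2\ (i\in L),\qquad|\Theta_J|^2\le16NB,\qquad|\pi\Theta|\le1.
\]
The map $\beta\mapsto\pi(V\beta)=(G\beta+\beta G)/2$ is self-adjoint on $\fa$, with spectrum in $[1/2,1]$.

Given $\Theta\in\CL$, take $L=\{i\notin H:|\theta_i|>2B^2\}$. Then $|L|\le N/B^3$ and $|\Theta_J|^2\le NB$. There is $\beta_0\in\fa$ with $|\beta_0|\le2\sqrt{NB}$ and $\pi(\Theta+V\beta_0)=0$. For $|\beta-\beta_0|\le1$, the rows of $V\beta$ outside $H$ have norm at most $3B^{3/2}$, and so $\Theta+V\beta\in\Omega_L$. Therefore
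\[
1_{\CL+V\fa}(\Theta)\le C\sum_L\int_\fa1_{\Omega_L}(\Theta+V\beta)\,d\beta.
\]
If $\Theta\in\Omega_L$ and $r=|\Theta-V\beta|$, then $|\beta|\le2r+2$ and $|\Theta|\le3r+2$. Hence $r^2/2\ge(|\Theta|^2+|\beta|^2)/52-1$. Changing variables and integrating over $\beta$, we find
\begin{equation}\label{eq:gauge}
\int_{\CL+V\fa}F\,e^{-\eps^2|\Theta|^2/2}d\Theta\le C\eps^{-k'}\sum_L\int_{\Omega_L}F\,e^{-\eps^2|\Theta|^2/52}d\Theta.
\end{equation}
Fix $L$ and put $J'=J\cap\CR$, so that $|J'|\ge(1-\alpha/4)N$. In $F$ we keep only the pairs inside $J$, the pairs between $L$ and $J$, and the pairs between $H$ and $J'$.

{\bf Step 3: The rows in $L$.} For $i\in L$ we have $\Psi(\Theta_JV_i)\le16B^3$. By \eqref{eq:phi} and subadditivity,
\[
\prod_{j\in J}|\phi_{s_{ij}}(t_{ij})|\le\exp\big(-\Psi(V_J\theta_i)/6+6B^3\big).
\]
By \eqref{eq:tail}, integration over $|\theta_i|\ge B^2$ gives at most $e^{-cB^4}$. So the rows in $L$ contribute a factor $e^{-cB^4|L|}$.

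{\bf Step 4: The rows in $J$.} For $|s|\le1$ we have $|\phi_s(t)|\le\exp(-\Gamma''(s)t^2/2+Ct^4)$. On $\Omega_L$, the product over the pairs inside $J$ is thus at most $e^{1-Q/2+f_1}$, where
\[
Q=\sum_{i<j\in J}\Gamma''(s_{ij})t_{ij}^2+2|\pi\Theta|^2,\qquad f_1=Cm_4\sum_{j\in J}\min(|\theta_j|,3B^2)^4.
\]
Let $\Sigma$ be the matrix of the quadratic form $Q$ on $\R^{J\times k}$. We have
\[
\sum_{i<j\in J}t_{ij}^2=\tr(\Theta_JG\Theta_J^T)+\tr\big((V_J^T\Theta_J)^2\big)-2\sum_{j\in J}\langle\theta_j,V_j\rangle^2\ge\tfrac34|\Theta_J|^2-|\pi\Theta|^2.
\]
Since $\Gamma''(s_{ij})=1+o(1)$, it follows that $\Sigma\ge I/2$.

The off-diagonal $k\times k$ blocks of $\Sigma$ are $O(|V_i||V_j|)$. As $\Gamma''(s)=1+\kappa_3s+O(s^2)$, the diagonal blocks are
\begin{equation}\label{eq:block}
\Sigma_{ii}=G+\kappa_3\sum_{j\in J}\langle V_i,\Lambda V_j\rangle V_jV_j^T+O\big(|V_i|^2(1+Nm_4)\big).
\end{equation}
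Let $M_1^J,M_3^J$ be the sums $M_1,M_3$ restricted to $J$. The middle term of \eqref{eq:block} has norm $O(\sqrt N|V_i||M_3^J|)$, where $|M_3^J|\le\sqrt{km_4}$. In particular $\Sigma_{ii}\le(1+o(1))I$. The sum over $i\in J$ of the trace of that term is $O(\sqrt N|M_1^J||M_3^J|)$.

Next, $|M_1^J-M_1|\le|L|BN^{-1/2}$, $|M_3^J-M_3|\le|L|B^3N^{-3/2}$ and $|M_1|\le\sqrt{kN}$. These give
\[
\sqrt N|M_1^J||M_3^J|\le\sqrt N|M_1||M_3|+|L|\le\Xi+|L|.
\]
Consequently
\[
\tr(\Sigma-I)\ge-N\mu-C(\Xi+B^2|L|),\qquad|\Sigma-I|^2\le C_1N\mu^2+C(\Xi+B^2|L|).
\]
Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, we conclude that
\begin{equation}\label{eq:detSigma}
(\det\Sigma)^{-1/2}\le\exp\big((\tfrac12+C_1\delta_1)N\mu+C(\Xi+B^2|L|)\big).
\end{equation}

From now on, $\E_\Sigma$ denotes expectation over a centered Gaussian $\Theta_J$ with covariance $\Sigma^{-1}$. The function $f_1$ has mean $O(Nm_4)$ and Lipschitz constant $O(B^8/\sqrt N)$. By Gaussian concentration, $\E_\Sigma e^{2f_1}\le e^{C\Xi}$.

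{\bf Step 5: The rows in $H$.} These rows must cancel the factor $e^{N\mu/2}$ in \eqref{eq:detSigma}. By \eqref{eq:phi} and \eqref{eq:regular}, the product over the pairs between $H$ and $J'$ is at most $e^{-f_2}$, where
\[
f_2=\frac{1-\delta_1}2\sum_{i\in H}\sum_{j\in J'}\psi(t_{ij}).
\]
Fix $\Theta_H$. Then $\sqrt{2f_2}$ is $\sqrt\mu$-Lipschitz in $\Theta_J$. Since $\Sigma_{jj}^{-1}\le(\Sigma^{-1})_{jj}\le2I$, the variance of $\langle\theta_j,V_i\rangle$ lies between $(1-o(1))|V_i|^2$ and $2|V_i|^2$. By \eqref{eq:shift},
\[
\E_\Sigma\psi(t_{ij})\ge(1-3\delta_1)|V_i|^2+\tfrac12\psi(\langle\theta_i,V_j\rangle).
\]
Lemma \ref{lem:gauss} now gives
\[
(\E_\Sigma e^{-2f_2})^{1/2}\le\exp\Big(-\frac{\E_\Sigma f_2}{1+4\mu}\Big)\le\exp\Big(-(\tfrac12-5\delta_1)N\mu-\frac15\sum_{i\in H}\Psi(V_{J'}\theta_i)\Big).
\]
Apply the Cauchy--Schwarz inequality to $\E_\Sigma e^{f_1-f_2}$, and then integrate over $\Theta_H$ using \eqref{eq:tail}. The last integration costs $C^{|H|}\le e^{\delta_1N\mu}$. Altogether,
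\[
\int_{\Omega_L}F\,e^{-\eps^2|\Theta|^2/52}d\Theta\le(2\pi)^{Nk/2}\exp\big(C\Xi+C_1\delta_1N\mu+(CB^2-cB^4)|L|\big).
\]
The factors depending on $L$ sum to at most $(1+e^{-B})^N\le2$. Together with \eqref{eq:Delta} and \eqref{eq:gauge}, this is the required bound for the low frequencies.

\section{Proof of Theorem \ref{thm:local}: treatment for high frequencies}

Here we can afford to lose $C^N$, because we will gain $N^{-cN}$. Put $B_0=B^{1/3}=N^{1/300}$. Call a set $I$ \emph{admissible} if $|I|\le N/(6000k)$, $I\subset\CR$, and
\begin{equation}\label{eq:adm}
V_I^TV_I\ge c_1I_k,\qquad\Psi(V_It)+\eps^2|t|^2\ge c_1\min(|t|^2,N)\quad(t\in\R^k).
\end{equation}
Admissibility depends only on $V_I$. It implies \eqref{eq:tail} with $I$ in place of $J$.

For a suitable constant $c_1>0$, every $V\in\CG(\eps)$ has an admissible set. To see this, keep each element of $\CR$ independently with probability $1/(12000k)$. The size bound and the first inequality in \eqref{eq:adm} hold with probability $1-o(1)$, by Chebyshev's inequality. The first inequality implies the second for $|t|\le c\sqrt N$, and the second is trivial for $|t|\ge\sqrt N/\eps$. For a fixed $t$ in between, it fails with probability at most $e^{-cN}$, by \eqref{eq:robust} and Chernoff's bound. A union bound over $O((\sqrt N/\eps)^k)$ integer points suffices, because $\sqrt\Psi$ is $1$-Lipschitz.

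For admissible $I$ and $s,t\in\R^k$, define
\[
\CN(s,t)=\big(\Psi(\Theta_Is+V_It)+\eps^2|t|^2\big)^{1/2}.
\]
This function is even and subadditive in $(s,t)$. Put
\[
\CE=\sum_{j=1}^N\CN(V_j,\theta_j)^2,\qquad W(\Theta_I)=\E_s\int e^{-\CN(s,t)^2/12}\,dt,
\]
where $s$ is centered Gaussian with covariance $I_k/N$. The $i$-th coordinate of $\Theta_IV_j+V_I\theta_j$ is $t_{ij}$. So each pair is counted at most twice in $\CE$, and \eqref{eq:phi} and \eqref{eq:regular} give
\begin{equation}\label{eq:energy}
F(\Theta)e^{-\eps^2|\Theta|^2/2}\le e^{N}e^{-\CE/6}e^{-\eps^2|\Theta_I|^2/4}.
\end{equation}

\subsection*{An inverse theorem}

\begin{lemma}\label{lem:inverse}
If $W(\Theta_I)>1/B_0$ and $\CE\le NB_0$, then $\Theta\in\CL+V\fa$.
\end{lemma}

\begin{proof}
Let $R(s)=\min_t\CN(s,t)$, and let $t(s)$ be a minimizer. The function $R$ is even, subadditive and continuous. Since $\CN(0,t-t(s))\le2\CN(s,t)$, we have
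\[
\CN(s,t)^2/12\ge R(s)^2/24+\CN(0,t-t(s))^2/96.
\]
By \eqref{eq:tail}, it follows that $W\le C\,\E_se^{-R(s)^2/24}$.

Put $\ell=N^{-1/2}$, and let $R_*$ be the maximum of $R(xe_l)$ over $0\le x\le\ell$ and $1\le l\le k$. Suppose $0<r\le R_*/3$. By continuity, one of these $k$ segments contains points $s_j$ with $R(s_j)=3rj$ for $1\le j\le R_*/3r$. The translates $\{R\le r\}+s_j$ are disjoint. So $\{R\le r\}$ occupies at most a fraction $Cr/R_*$ of any coordinate cube of side $\ell$. Summing over cubes gives $\P(R(s)\le r)\le Cr/R_*$ for all $r>0$. Hence $R_*W\le C$, and so $R_*\le CB_0$.

Fix $l$ and write $u(x)=t(xe_l)$. If $x,y,x+y\in[0,\ell]$, then
\[
\CN(0,u(x)+u(y)-u(x+y))\le3R_*=o(\sqrt N).
\]
By \eqref{eq:adm}, $|u(x)+u(y)-u(x+y)|\le D_0$, where $D_0=CB_0$. We now use the Hyers--Ulam argument. The function $v(x)=u(x)-xu(\ell)/\ell$ is bounded on $[0,\ell]$, obeys the same inequality, and vanishes at $\ell$. For $x\le\ell/2$ we have $|v(x)|\le(\sup|v|+D_0)/2$. For $x>\ell/2$ we have $|v(x)|\le|v(\ell-x)|+D_0$. Thus $\sup|v|\le3D_0$.

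Let $T$ be the $k\times k$ matrix with columns $t(\ell e_l)/\ell$. Since $\CN(0,t)\le2|t|$, we have shown that $\CN(xe_l,xTe_l)\le CB_0$ for $0\le x\le\ell$. By subadditivity,
\begin{equation}\label{eq:linear}
\CN(s,Ts)\le CB_0(1+\sqrt N|s|)\qquad(s\in\R^k).
\end{equation}
In particular,
\[
\CN(0,\theta_j-TV_j)\le\CN(V_j,\theta_j)+CB_0(1+\sqrt N|V_j|).
\]
Squaring, summing and using \eqref{eq:adm}, we get
\begin{equation}\label{eq:plus}
\sum_{j=1}^N\min(|\theta_j-TV_j|^2,N)\le CNB_0^2.
\end{equation}

On the other hand, $\ell^{-1}\int_0^\ell\psi(xy)\,dx\ge c\min(\ell^2y^2,1)$ for all real $y$. Averaging the square of \eqref{eq:linear} over $s=xe_l$ therefore gives
\[
\sum_{i\in I}\min(|\theta_i+T^TV_i|^2,N)\le CNB_0^2.
\]
Comparing with \eqref{eq:plus}, we obtain $\sum_{i\in I}\min(|(T+T^T)V_i|^2,N)\le CNB_0^2$. As $I\subset\CR$ and $V_I^TV_I\ge c_1I_k$, this sum is at least $c\min(|T+T^T|^2,N^2)$. So $|T+T^T|^2\le CNB_0^2$.

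It follows that \eqref{eq:plus} remains true with $T$ replaced by $\beta=(T-T^T)/2$. The rows of $\Theta+V\beta$ are $\theta_j-\beta V_j$, and $CB_0^2\le B$. Hence $\Theta+V\beta\in\CL$.
\end{proof}

\subsection*{A volume estimate}

\begin{lemma}\label{lem:volume}
Let $I$ be admissible and let $n=\lceil N/5\rceil$. Then $\int e^{-\CN(s,t)^2/12}dt\le C$ for all $s$ and $\Theta_I$, and
\[
\int W(\Theta_I)^ne^{-\eps^2|\Theta_I|^2/4}\,d\Theta_I\le C^NB_0^{N/20}.
\]
\end{lemma}

\begin{proof}
Let $\zeta\in\R^I$ have independent compound Poisson coordinates with characteristic function $e^{-\psi/12}$. Let $\nu$ be the law of $\zeta$ multiplied by the positive weight
\[
\int e^{i\langle\zeta,V_It\rangle-\eps^2|t|^2/12}\,dt.
\]
Its Fourier transform is
\[
\widehat\nu(x)=\int e^{-(\Psi(x+V_It)+\eps^2|t|^2)/12}\,dt.
\]
By positivity and \eqref{eq:tail}, $\widehat\nu(x)\le\widehat\nu(0)\le C$. This is the first assertion.

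Moreover $W(\Theta_I)=\int e^{-|\Theta_I^T\zeta|^2/2N}d\nu$. With $d=|I|$, the integral in the lemma therefore equals
\begin{equation}\label{eq:detint}
(2\pi)^{dk/2}\int\det\Big(\frac{\eps^2}2I_d+\frac1N\sum_{j=1}^n\zeta_j\zeta_j^T\Big)^{-k/2}d\nu(\zeta_1)\cdots d\nu(\zeta_n).
\end{equation}

\begin{claim}\label{claim:rank}
There is a constant $C_2$, independent of $c_*$, such that $\nu\{|P\zeta|\le1\}\le e^{-cp}$ for every orthogonal projection $P$ of rank $p\ge C_2\log N$.
\end{claim}

To prove the claim, let $g$ be a standard Gaussian vector in the range of $P$, and let $\eta\le1$ be a small constant. Then $\nu\{|P\zeta|\le1\}\le2\,\E\widehat\nu(\eta g)$. We split this expectation, and the integral defining $\widehat\nu$, into three parts.

The event $|g|^2>4p$ contributes at most $Ce^{-p/2}$.

If $|g|^2\le4p$ and $|t|\ge\sqrt N$, then by \eqref{eq:adm}
\[
\Psi(\eta g+V_It)+\eps^2|t|^2\ge c_1N/2-4\eta^2N+\eps^2|t|^2/2.
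\]
For small $\eta$, this part contributes at most $C\eps^{-k}e^{-cN}$.

For each fixed $t$, \eqref{eq:shift} gives $\E\Psi(\eta g+V_It)\ge cp$, because the variances of the coordinates of $g$ are at most one and sum to $p$. By Lemma \ref{lem:gauss}, the region $|t|\le\sqrt N$ contributes at most $CN^{k/2}e^{-cp}$. This proves the claim.

Now go through $\zeta_1,\dots,\zeta_n$ in order. Select a vector if its distance from the span of those already selected exceeds one. Suppose that $d-p$ vectors are selected. Their Gram determinant is at least one, so the determinant in \eqref{eq:detint} is at least $(\eps^2/2)^pN^{-d}$.

There are at most $2^n$ patterns of selected indices, and each has mass at most $C^n$. If $p\ge C_2\log N$, we can do better. Each of the at least $n-d\ge N/6$ rejected vectors lies within distance one of a subspace of codimension at least $p$, determined by the earlier vectors. By the claim, such a pattern has mass at most $C^ne^{-cpN/6}$. So \eqref{eq:detint} is at most
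\[
C^NN^{dk/2}\Big(\eps^{-kC_2\log N}+\sum_{p\ge1}\big(\eps^{-k}e^{-cN/6}\big)^p\Big).
\]
Here $N^{dk/2}\le B_0^{N/40}$. For $c_*$ small enough, the bracket is at most $2B_0^{N/40}$.
\end{proof}

\subsection*{Putting things together}
By \eqref{eq:energy}, Lemma \ref{lem:inverse} and $\Delta\le CN$, the high frequencies in \eqref{eq:fourier} are accounted for by
\begin{multline*}
p_1(V)=C^N\sum_{I\text{ admissible}}\int\big(1_{W(\Theta_I)\le1/B_0}+e^{-NB_0/12}\big)\\
\times\exp\Big(-\frac1{12}\sum_{j\notin I}\CN(V_j,\theta_j)^2-\frac{\eps^2|\Theta_I|^2}4\Big)d\Theta.
\end{multline*}
This function does not depend on $\lambda$.

To integrate it, fix $I$ and a set $I'\supset I$ of size $\lfloor N/2\rfloor$. For $j\notin I'$, the integral over $\theta_j$ is at most $C$, by Lemma \ref{lem:volume}. What remains depends only on $V_{I'}$. By Fact \ref{fact:corner}, at a cost of $C^N$ we may take the rows in $I'\setminus I$ to be independent Gaussians, independent of $V_I$. Averaging over such a row and integrating over the corresponding $\theta_j$ gives exactly $W(\Theta_I)$.

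There are at least $n+N/4$ such rows, and $W\le C$. Summing over at most $2^N$ sets $I$ and using Lemma \ref{lem:volume}, we obtain
\[
\int p_1\,d\sigma\le C^NB_0^{-N/4}B_0^{N/20}\le N^{-cN}.
\]
This completes the proof of Theorem \ref{thm:local}.\qed

\section{Excluding additive structure: proof of Theorem \ref{thm:structure}}

For $D\in\{2^j\tau\sqrt N:j\ge0\}$, let $S_D$ be the set of frames $V$ such that $\Psi(Vt)\le16\alpha N$ for some $t\in\Z^k$ with $D/2\le|t|\le3D$.

\begin{lemma}\label{lem:SD}
We have $\sigma(S_D)\le(7D)^kC_0^N\alpha^{N/5}$.
\end{lemma}

\begin{proof}
The event $\{\chi=1,|\bar\xi|\ge1\}$ has probability $\rho_0>0$. Let $g$ be standard Gaussian. Applying Jensen's inequality on this event, we get for $r\ge\tau/2$
\[
\E e^{-\psi(rg)/\alpha}\le\sup_{|y|\ge\tau/2}\E e^{-\rho_0(1-\cos yg)/\alpha}\le C_0\sqrt\alpha.
\]
For fixed $t$, the vector $Vt$ is uniform on the sphere of radius $|t|\ge\tau\sqrt N/2$. Fact \ref{fact:corner} with $k=1$ and Markov's inequality give
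\[
\sigma\{\Psi(Vt)\le16\alpha N\}\le C_0^Ne^{16N}(C_0\sqrt\alpha)^{\lfloor N/2\rfloor}.
\]
It remains to sum over $t$.
\end{proof}

Suppose that $\|A\|\le3\sqrt N$, and that $(U,\lambda)$ is as in Theorem \ref{thm:structure} but $U\notin\CG(\eps)$. Let $t_*$ be a shortest vector with $|t_*|\ge\tau\sqrt N$ and $\Psi(Ut_*)\le4\alpha N$. Then $|t_*|\le\sqrt{\alpha N}/\eps$. Choose $D$ with $D\le|t_*|<2D$, and put
\[
\eps'=\sqrt{\alpha N}/D\in[\eps,\sqrt\alpha/\tau],\qquad\rho=\gamma\tau\eps'/2.
\]
Note that $\eps'\le1$, $\rho\le\gamma\sqrt\alpha/2$ and $\rho D\le\sqrt{\alpha N}/2$.

We claim that every frame $V$ with $|V-U|\le\rho$ lies in $S_D\cap\CG(\eps')$. Such a frame is $1$-flat. For $\tau\sqrt N\le|t|<D$ we have
\[
\sqrt{\Psi(Vt)}\ge2\sqrt{\alpha N}-\rho D\ge\sqrt{\alpha N},
\]
while $\eps'^2|t|^2\ge\alpha N$ for $|t|\ge D$. So $V\in\CG(\eps')$. Rounding $t_*$ to an integer point shows that $V\in S_D$.

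These frames form a set of measure at least $(\rho/3\sqrt k)^{Nk}$, because $\CV$ is homogeneous and has a $\rho$-net of size at most $(3\sqrt k/\rho)^{Nk}$. Moreover $|Z_{\lambda'}(V)|\le9\sqrt{kN}\eps'$ whenever $|\lambda'-\lambda|\le\eps'$. As $\rho/\eps'$ does not depend on $\alpha$, we obtain
\begin{equation}\label{eq:stop}
\int_{(S_D\cap\CG(\eps'))\times\CQ}e^{-|Z_{\lambda'}(V)|^2/2\eps'^2}\,d\fm(V,\lambda')\ge C_0^{-N}\eps'^{\,Nk+k}.
\end{equation}

For fixed $D$, Theorem \ref{thm:local} bounds the expectation of the left side by
\[
\eps'^{\,Nk-k'}\big(C\sigma(S_D)^{1/2}+N^{-cN}\big).
\]
Since $\eps'\ge e^{-N}$, both $\eps'^{-k-k'}$ and $(7D)^k$ are at most $C_0^N$. By Lemma \ref{lem:SD}, the probability of \eqref{eq:stop} is at most
\[
C_0^N\big(C\alpha^{N/10}+N^{-cN}\big).
\]
We choose $\alpha$ so small that this is at most $e^{-N}$ for large $N$. There are $O(N)$ possible values of $D$, so the theorem follows.\qed

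\section{Proof of Theorem \ref{thm:det}}

Let $A_n$ be the upper left $n\times n$ block of $A$, and put $P_n(z)=\det(z-A_n)$, with $P_0=1$. Let $\He_j$ be the monic Hermite polynomials, so that $\He_{j+1}=z\He_j-\He_j'$. On real polynomials $P=\sum_{l=0}^nq_l\He_{n-l}$ define the Hilbert norm
\[
\|P\|_n^2=\sum_{l=0}^nq_l^2\,\frac{(n-l)!}{n!}\Big(\frac n{N+1}\Big)^l,\qquad\|1\|_0=1.
\]
The $l$-th weight equals $(N+1)^{-l}\prod_{j<l}n/(n-j)$, which is nonincreasing in $n$. So for $\deg P\le n-1$,
\begin{equation}\label{eq:contract}
\|zP-P'\|_n\le\|P\|_{n-1}.
\end{equation}

For $1\le n\le N$, put $u=n/(N+1)$ and define $s$ by $1+2s=1/u$. Let $\omega=X+iY$, where $X,Y$ are independent centered Gaussians of variances $1+s$ and $s$. The generating function $e^{tz-t^2/2}$ shows that the $\He_j(\omega)$ are orthogonal, with $\E|\He_j(\omega)|^2=j!\,u^{-j}$. Thus
\begin{equation}\label{eq:plane}
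\|P\|_n^2=\frac{u^n}{n!}\,\E_\omega|P(\omega)|^2.
\end{equation}

Let $x=(a_{1n},\dots,a_{n-1,n})^T$ and $G(z)=(z-A_{n-1})^{-1}$. By the Schur complement formula,
\[
P_n=(zP_{n-1}-P_{n-1}')-R_n,\qquad R_n=P_{n-1}\cdot(a_{nn}+x^TGx-\tr G).
\]
Here $R_n$ is a real polynomial with $\E(R_n\mid A_{n-1})=0$. Minkowski's inequality and the Hanson--Wright inequality \cite{RV-HW} give
\[
\E\big(\|R_n\|_n^p\mid A_{n-1}\big)^{2/p}\le C\,\frac{u^n}{n!}\,\E_\omega|P_{n-1}(\omega)|^2\big(1+|G(\omega)|^2\big).
\]

All roots of $P_{n-1}$ are real. So for fixed $X$ we can write $|P_{n-1}(\omega)|^2=\sum_jc_jY^{2j}$ with $c_j\ge0$. Differentiating in $Y^2$ gives
\[
|P_{n-1}(\omega)|^2|G(\omega)|^2=\sum_{j\ge1}jc_jY^{2j-2}.
\]
Since $j\,\E Y^{2j-2}\le\E Y^{2j}/s$, we may replace $1+|G(\omega)|^2$ above by
\[
1+\frac1s\le\frac{2(N+1)}{N+1-n}.
\]
Also, comparing the weights term by term,
\[
\frac{u^n}{n!}\,\E_\omega|P_{n-1}(\omega)|^2\le\frac e{N+1}\|P_{n-1}\|_{n-1}^2.
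\]
We have shown that
\begin{equation}\label{eq:noise}
\E\big(\|R_n\|_n^p\mid A_{n-1}\big)^{2/p}\le\frac C{N+1-n}\|P_{n-1}\|_{n-1}^2.
\end{equation}

For random vectors $X_1,X_2$ in a Hilbert space with $\E(X_2\mid X_1)=0$, and $p\ge2$, one has
\[
\|X_1+X_2\|_{L^p}^2\le\|X_1\|_{L^p}^2+(p-1)\|X_2\|_{L^p}^2
\]
(compare \cite{Pi}). Indeed, the function $t\mapsto\|X_1+tX_2\|_{L^p}^2$ has derivative zero at $0$, and by H\"older's inequality its second derivative is at most $2(p-1)\|X_2\|_{L^p}^2$. Applying this with \eqref{eq:contract} and \eqref{eq:noise}, we obtain
\[
\big(\E\|P_N\|_N^p\big)^{2/p}\le\prod_{n=1}^N\Big(1+\frac C{N+1-n}\Big)\le N^{C'}.
\]

Finally take $n=N$, so that $s=1/(2N)$ and $u^N\ge1/e$. For real $y$ with $|y|\le3\sqrt N$, the density of $\omega$ is at least $c\sqrt Ne^{-y^2/2}$ on the disc of radius $N^{-1/2}$ centered at $y+iN^{-1/2}$. The mean value inequality and \eqref{eq:plane} give $\CD^2\le C\sqrt N\|P_N\|_N^2$. This completes the proof.\qed

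\section{Applications: proof of Corollaries \ref{cor:Levy}, \ref{cor:ETH} and \ref{cor:gap}}

In each case we only have to estimate $\sigma(S^+)$.

\begin{proof}[Proof of Corollary \ref{cor:Levy}]
We may assume $t\le2\sqrt N$. Let $S=\{|f-M_f|\ge t/\sqrt N\}$. L\'evy's inequality \cite{MS} states that $\sigma\{|f-M_f|\ge s\}\le2e^{-(N-2)s^2/2}$. Taking $s=t/\sqrt N-e^{-cN}$ gives $\sigma(S^+)\le Ce^{-t^2/2}$. Now apply Theorems \ref{thm:main} and \ref{thm:normal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ETH}]
Let $g$ be a standard Gaussian vector and let $v=g/|g|$. Then $N\langle v,Mv\rangle=\E(\langle g,Mg\rangle\mid v)$. By Jensen's inequality, this variable obeys the same exponential moment bounds as $\langle g,Mg\rangle$. Hence
\[
N|\langle v,Mv\rangle|\le C(\sqrt t\,|M|+t\|M\|)
\]
outside a set of measure $2e^{-2t}$. If $(v_1,v_2)$ is a uniform frame, then the vectors $(v_1\pm v_2)/\sqrt2$ are uniform. So polarization gives the same estimate for $\langle v_1,Mv_2\rangle$, outside a set of measure $4e^{-2t}$. Passing to $S^+$ changes these forms by $O(e^{-cN}\|M\|)$. Apply Theorem \ref{thm:main} with $\delta=1/2$ and $k=1,2$.
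\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
For (i), write $v=g/|g|$ again and fix a small $\eta'>0$. We have $\P(|g_1|\le x)=\sqrt{2/\pi}\,x(1+O(x^2))$. Suppose that $m/N$ is small enough. By Chernoff's bound, the following hold outside an event of probability $Ce^{-cm}$. First, $|g|^2=(1+O(\eta'))N$. Second, for all $\eta'm\le j\le m$, the $j$-th smallest of the $|g_i|$ equals $(1+O(\eta'))\sqrt{\pi/2}\,j/N$. Summing squares, we get
\[
\min_{|I|=m}|v_I|^2=(1+O(\eta'))\frac\pi6\Big(\frac mN\Big)^3,
\]
with an absolute implied constant. The function $\min_{|I|=m}|v_I|$ is $1$-Lipschitz, so Theorem \ref{thm:main} applies. The factor $N^C$ is absorbed when $m/\log N$ is large enough.

For (ii), Fact \ref{fact:corner} shows that any $k$ rows of a uniform frame have density at most $N^C$. So $\sigma\{|\det V_I|\le x\}\le N^Cx^{1/k}$ for $|I|=k$. If $S$ is the set of frames with a vanishing minor, it follows that $\sigma(S^+)\le N^Ce^{-cN/k}$.
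\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:flat}}\label{app}

Fix a small $\eta>0$. All statements below hold with probability $1-O(e^{-cN})$, where $c$ depends on $\eta$. We first show that
\begin{equation}\label{eq:norm}
\|A\|\le(2+\eta)\sqrt N.
\end{equation}
By truncating and centering, write $A=A'+A''$. Here the entries of $A'$ are bounded and have variance at most one, and those of $A''$ are subgaussian with variance at most $\eta^2$. The F\"uredi--Koml\'os bound and Talagrand's inequality give $\|A'\|\le(2+\eta)\sqrt N$; see \cite[Section 2.3]{Tao}. After adjusting $\eta$, it suffices to prove $\|A''\|\le C\eta\sqrt N$ with an absolute constant $C$.

Let $z$ be a fixed unit vector supported on a set $I$ with $|I|\le N^{2/3}$. The coordinates of $A''z$ outside $I$ are independent, so Bernstein's inequality gives $|(A''z)_{I^c}|\le2\eta\sqrt N$. The subgaussian tail bound gives $|\langle A''z,z\rangle|\le\eta\sqrt N$. A union bound over $e^{o(N)}$ supports and net points shows that $|A''z|\le C\eta\sqrt N|z|$ for all $z$ with at most $N^{2/3}$ nonzero coordinates.

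Next fix $y$ with $|y|\le1$ and $\|y\|_\infty\le N^{-1/3}$. All coefficients of the linear form $\eta^{-1}\sqrt N\langle A''y,y\rangle$ in the entries are $o(1)$. Hence
\[
\E\exp\big(\pm\eta^{-1}\sqrt N\langle A''y,y\rangle\big)\le e^{2N},
\]
and $|\langle A''y,y\rangle|\le6\eta\sqrt N$ except with probability $2e^{-4N}$. Now take a $\frac14$-net of the sphere with at most $9^N$ points. Split each point as $x=y+z$, where $z$ consists of the coordinates exceeding $N^{-1/3}$ in absolute value. The identity $\langle A''x,x\rangle=\langle A''y,y\rangle+\langle A''z,x+y\rangle$ proves \eqref{eq:norm}.

Cover $[-(2+\eta)\sqrt N,(2+\eta)\sqrt N]$ by $O(1/\eta)$ intervals of length $2\eta\sqrt N$, each having at least half of its length inside $[-2\sqrt N,2\sqrt N]$. Each interval contains at least $3c_0\eta^{3/2}N$ eigenvalues, for an absolute constant $c_0>0$. This follows from the semicircle law and the bounded differences inequality, because resampling a row and the corresponding column changes the count by $O(1)$.

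Let $|I|\le\kappa N$. Let $A^{(I)}$ be the principal submatrix on $I^c$, and let $X$ be the $I^c\times I$ block of $A$. For each of our intervals, consider the corresponding spectral subspace of $A^{(I)}$. In the setting of Theorem \ref{thm:normal}, intersect it with $\Bw_{I^c}^\perp$. Let $P$ be the orthogonal projection onto the resulting subspace. It is independent of $X$, and by interlacing its rank $p$ is at least $c_0\eta^{3/2}N$ when $\kappa$ is small.

Whenever $p\ge c_0\eta^{3/2}N$, the Hanson--Wright inequality and a net argument give $|PXy|\ge\sqrt p\,|y|/2$ for all $y\in\R^I$, except with conditional probability $C^{|I|}e^{-cp}$. For small $\kappa$ we can take a union bound over $I$ and over the intervals.

Finally let $u$ be a column of a solution. Then $(A-x)u=0$ for an eigenvalue $x$, or $x=0$ and $Au\in\R\Bw$. Choose an interval containing $x$. In both cases
\[
|PXu_I|=|P(A^{(I)}-x)u_{I^c}|\le2\eta\sqrt N.
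\]
Therefore $|u_I|\le4c_0^{-1/2}\eta^{1/4}$, which is at most $\delta'/\sqrt k$ for small $\eta$.\qed

\end{document}
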